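# The Balmer spectrum of pseudo-coherent complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the radical thick tensor ideals of $\mathbf D^-_{\mathrm{coh}}(X)$ and determine its Balmer spectrum for every quasi-excellent noetherian scheme of finite dimension and for every noetherian local ring. This was previously known for artinian rings and discrete valuation rings. We prove a valuative criterion for tensor generation, describe all prime ideals, and identify the lattice of principal radical ideals geometrically. The main tool is a tensor nilpotence theorem in which discrete valuation rings replace fields and the exponent is uniform.

## 1. Introduction

For a noetherian scheme $X$, let $\mathcal D(X)=\mathbf D^-_{\mathrm{coh}}(X)$ be the tensor triangulated category of pseudo-coherent complexes. For a ring we write $\mathcal D(R)=\mathbf D^-_{\mathrm{fg}}(R)$. Let $\langle F\rangle$ be the thick tensor ideal generated by $F$. Its radical $\sqrt{\langle F\rangle}$ consists of the objects with a tensor power in $\langle F\rangle$.

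### Previous results

Thick tensor ideals of perfect complexes are classified by supports [Hop, Ne, Th], and their Balmer spectrum is $X$ [Ba]. For $\mathcal D(X)$ the following was known.

- Matsui and Takahashi [MT] classified the ideals of $\mathcal D(R)$ generated by bounded complexes, and all ideals when $R$ is artinian.
- Sanders and Zhang [SZ] computed $\operatorname{Spc}\mathcal D(V)$ for a discrete valuation ring (DVR) $V$, in terms of growth rates of sequences of integers.
- Sanders [Sa] proved that the fibres of $\operatorname{Spc}\mathcal D(X)\to X$ are irreducible, extending a result of [MT].
- Zhu [Zh] proved that, for non-artinian $R$, the space $\operatorname{Spc}\mathcal D(R)$ has the spectrum of some $\mathcal D(V)$ as a retract, and so is not noetherian. Zhu asks for a description over a general ring, and asks how much of a tensor ideal is determined by cohomology.

To our knowledge the spectrum was not known for $\mathbb Z$, for $k[x]$, or for any ring of dimension at least two.

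### Results

Call a noetherian ring *admissible* if it is semilocal, or quasi-excellent of finite dimension, or regular of finite dimension. Call a scheme *admissible* if it has a finite open cover by spectra of admissible rings. This includes all schemes of finite type over a field or over $\mathbb Z$.

An *arc* of $X$ is any morphism $\gamma\colon\operatorname{Spec}V\to X$ with $V$ a DVR. We write $t$ for a uniformizer, put $t^\infty=0$, and write $E_V$ for the derived pullback of $E$. **We grade homologically.** For $E\in\mathcal D(X)$ define
$$
\ell_n(E,\gamma)=\min\{a\in\mathbb N\cup\{\infty\}: t^aH_i(E_V)=0\text{ for all }i\le n\}.
$$
Write $E\preceq F$ if there is an integer $A\ge1$ such that
$$
\ell_n(E,\gamma)\le A\,\ell_{An}(F,\gamma)\qquad\text{for all }n\ge1\text{ and all arcs }\gamma .
$$

**Theorem A (valuative criterion).** *Let $X$ be admissible and $E,F\in\mathcal D(X)$. Then $E\in\sqrt{\langle F\rangle}$ if and only if $E\preceq F$.*

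The constant must be independent of the arc. For example, let $p_n$ be the $n$th prime. The complexes $\bigoplus\mathbb Z/p_n[n]$ and $\bigoplus\mathbb Z/p_n^n[n]$ generate the same radical ideal over every DVR, but not over $\mathbb Z$.

The classifying lattice can be described without complexes. A *virtual subscheme* of $X$ is a proper surjection $Z\to X$ together with a closed subscheme $\Delta\subseteq Z$ whose two inverse images in $Z\times_XZ$ are equal as subschemes. Let $A\Delta$ be defined by the $A$th power of the ideal of $\Delta$. Write $\Delta\le\Delta'$ if $\Delta$ is contained in $\Delta'$ after pullback to some proper surjective $X$-scheme mapping to both $Z$ and $Z'$.

Preorder the sequences $\Delta_1\le\Delta_2\le\cdots$ of virtual subschemes by
$$
\Delta_\bullet\preceq\Delta'_\bullet\iff\text{there is }A\ge1\text{ with }\Delta_n\le A\Delta'_{An}\text{ for all }n\ge1 .
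$$
Let $\mathcal L(X)$ be the associated partially ordered set.

**Theorem B (classification).** *Let $X$ be admissible. The lattice of principal radical ideals of $\mathcal D(X)$ is isomorphic to $\mathcal L(X)$. Consequently, radical thick tensor ideals of $\mathcal D(X)$ correspond bijectively to ideals of the distributive lattice $\mathcal L(X)$, and*
$$
\operatorname{Spc}\mathcal D(X)\cong(\operatorname{Spec}\mathcal L(X))^{\vee},
$$
*where $\vee$ denotes the Hochster dual.*

For a DVR this recovers the main theorem of [SZ]. Ordinary closed subschemes suffice for Dedekind domains, but not for the affine plane (Examples 6.4 and 6.5).

**Theorem C (the primes).** *Let $X$ be admissible. Take a set $I$, an ultrafilter $\mathcal U$ on $I$, and for each $i\in I$ an arc $\gamma_i$ and integers $n_i,e_i\ge1$. Then*
$$
\Big\{E\in\mathcal D(X):\ \lim_{\mathcal U}\frac{\ell_{An_i}(E,\gamma_i)}{e_i}=0\ \text{ for every integer }A\ge1\Big\}
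$$
*is a prime ideal, and every prime ideal has this form.*

These theorems rest on the following.

**Theorem D (valuative nilpotence).** *Let $X$ be admissible. There is an integer $k$, depending only on $X$, such that $f^{\otimes k}=0$ for every morphism $f$ in $\mathcal D(X)$ with $f_V=0$ along all arcs. For a regular ring of dimension $d$ one may take $k=2d+2$.*

The classical nilpotence theorem [Hop, Ne, Th] tests on fields, requires a perfect source, and has no uniform exponent. Fields do not suffice here: multiplication by $t$ on $\bigoplus V/t^n[n]$ vanishes over every field but is not tensor nilpotent.

Section 7 gives three further results.

- The number of cones needed in the Hopkins–Neeman theorem for perfect complexes is computed up to a factor depending only on the ring.
- Over a regular ring, homology determines the radical ideal of every complex if and only if the dimension is at most two.
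- The criterion of Theorem A fails for every noetherian ring of infinite dimension. So for quasi-excellent rings and for regular rings our hypothesis is necessary.

We do not give a classification for noetherian schemes that are not admissible.

### Sources of the methods

Proposition 3.1 is a statement of Briançon–Skoda type. Its proof uses the blow-up method of [LT, MMRS] and Rees's description of integral dependence of modules by minors [Re]. Combining Gabber's uniformization theorem with descendability is an idea of Aoki [Ao]. Diembeck [Di] proves related uniform bounds for birational morphisms. The use of the fibre of a coevaluation map goes back to [Hop, Th]. Slowing down growth by tensor powers is an idea of [SZ].

## 2. Preliminaries

Tensor products of complexes are derived. Over a ring, we represent objects by bounded-below complexes of finite projective modules, which may be chosen free. We write $E_{\le n}$ and $E_{\ge n}$ for the brutal truncations, which are a subcomplex and a quotient of $E$ respectively.

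A sum $\bigoplus_{n\ge0} T_n$ of objects of $\mathcal D(X)$ is *locally finite* if $T_n$ has homology in degrees $\ge c_n$, with $c_n\to\infty$. Such a sum lies in $\mathcal D(X)$. Over a ring it is also the product.

We use the following published results.

**(F1)** If $R$ is regular and $Z\to\operatorname{Spec}R$ is proper and surjective, then $R\to\mathbf R\Gamma(Z,\mathcal O_Z)$ splits in $\mathbf D(R)$ [Bh]. We need only the case of a blow-up.

**(F2)** If $R$ is quasi-excellent, there is a regular $R$-algebra $S$ of finite type such that $\operatorname{Spec}S\to\operatorname{Spec}R$ is an h-cover (Gabber [ILO, Exp. VII, Thm. 1.1]). For such a cover, the fibre $\eta\colon W\to R$ of $R\to S$ satisfies $\eta^{\otimes m}=0$ in $\mathbf D(R)$ for some $m$ [BS, Lemma 11.20, Prop. 11.25].

**(F3)** For $U$ open in a noetherian scheme $X$, the restriction $\mathcal D(X)\to\mathcal D(U)$ is a Verdier localization ([Mi, Thm. 3.2] and [St, Tag 0FDB]; see [Zh, §5.1]).

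**(F4)** The radical of a thick tensor ideal is the intersection of the primes containing it. The primes containing an ideal are the inverse images of the primes of the quotient [Ba, Lemma 4.2, Prop. 3.11]. The principal radical ideals form a distributive lattice. Its ideals correspond to the radical ideals, and its spectrum is Hochster dual to the Balmer spectrum [KP, §3].

Over a DVR $V$, let $K(a)$ be the complex $V\xrightarrow{t^a}V$ in degrees $1,0$ for $0\le a<\infty$, and let $K(\infty)=V$. We call $K(a)[i]$ *elementary*, of *exponent* $a$ and *degree* $i$. By Smith normal form, a bounded-below complex of finite free $V$-modules is, as a complex, a direct sum of elementary complexes, with finitely many in each degree. Hence $\ell_n(E,\gamma)$ is the largest exponent of an elementary summand of $E_V$ of degree at most $n$, or $0$ if there is none.

**Lemma 2.1.** *Fix an arc and omit it from the notation in (1)–(3).*

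1. *$\ell_n(E)$ is nondecreasing in $n$. We have $\ell_n(E[1])=\ell_{n-1}(E)$ and $\ell_n(E\oplus F)=\max(\ell_n(E),\ell_n(F))$. For a triangle $E'\to E\to E''$ we have $\ell_n(E)\le\ell_n(E')+\ell_n(E'')$.*
2. *$\ell_n(E\otimes F)=\max_{i+j=n}\min(\ell_i(E),\ell_j(F))$. In particular $\ell_n(E^{\otimes q})=\ell_{\lfloor n/q\rfloor}(E)$, and $\ell_n(E\otimes F)\le\ell_n(E)$ if $F$ lies in degrees $\ge0$.*
3. *An extension of DVRs multiplies $\ell_n$ by the ramification index.*
4. *The relation $\preceq$ is a preorder, and $\{E:E\preceq F\}$ is a radical thick tensor ideal.*

*Proof.* Parts (1) and (3) are immediate. The product $K(a)\otimes K(b)$ is $K(\min(a,b))$, plus a second copy shifted by one if $a$ and $b$ are both finite. This gives (2).

The relation $\preceq$ is clearly reflexive and transitive. Since $\ell_{n+1}\le\ell_{2n}$ for $n\ge1$, parts (1) and (2) give $E[j]\preceq E$, $E\otimes W\preceq E$ and $E\preceq E^{\otimes q}$. Together with (1), this proves (4). ∎

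**Lemma 2.2.** *Let $Y$ be an integral noetherian scheme. Let $I\subseteq J$ be coherent ideals with $J\ne0$ and $IV=JV$ along every arc of $Y$. Then $I\mathcal O_Z=J\mathcal O_Z$ on the blow-up $Z$ of $J$.*

*Proof.* Since $J\mathcal O_Z$ is invertible, $I\mathcal O_Z=\mathfrak b\cdot J\mathcal O_Z$ for an ideal $\mathfrak b$. Each local ring of $Z$ has an injective local homomorphism to a DVR $V$: use [St, Tag 00PH], or a power series ring if the local ring is a field. Then $\mathfrak bJV=JV\ne0$, so $\mathfrak bV=V$. Thus $\mathfrak b$ is the unit ideal. ∎

**Lemma 2.3.** *Let $f\colon M\to M'$ be a morphism in $\mathbf D_{\mathrm{qc}}(Y)$, with $Y$ noetherian. If $f$ vanishes on each member of an open cover $U_1,\dots,U_k$, then $f^{\otimes k}=0$.*

*Proof.* Let $j_i$ be the inclusion of $U_i$. By adjunction, $f$ factors through the fibre $M_i$ of $M'\to\mathbf Rj_{i*}j_i^*M'$, and $M_i|_{U_i}=0$. So $f^{\otimes k}$ factors through $M_1\otimes\dots\otimes M_k=0$. ∎

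Finally, let $f\colon W\to E$ have cone $G$. The octahedral axiom gives triangles
$$
W^{\otimes j}\otimes G\longrightarrow\operatorname{cone}(f^{\otimes(j+1)})\longrightarrow\operatorname{cone}(f^{\otimes j})\otimes E. \tag{2.1}
$$
Hence $\operatorname{cone}(f^{\otimes k})\in\langle G\rangle$ for all $k$. In particular, if $f^{\otimes k}=0$, then $E^{\otimes k}\in\langle G\rangle$.

## 3. Valuative nilpotence

**Proposition 3.1.** *Let $R$ be an admissible ring. There is an integer $N=N(R)$ with the following property. If $M\in\mathcal D(R)$ and $z\colon R\to M$ vanishes along every arc, then $z^{\otimes N}=0$. If $R$ is regular of dimension $d$, one may take $N=d+1$.*

*Proof. Regular rings.* We may assume that $R$ is a domain. Represent $M$ by a complex of finite free modules and $z$ by a cycle in $M_0$. Let $\partial\colon M_1\to M_0$ be the differential and $r$ its rank. By hypothesis $z\in\partial(M_1\otimes V)$ along every arc.

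Using the arc $R\to(\operatorname{Frac}R)[[t]]$, we see that $z$ lies in the image of $\partial$ over $\operatorname{Frac}R$. If $r=0$, then $z=0$. Otherwise let $I\subseteq J$ be the ideals of $r\times r$ minors of $\partial$ and of the augmented matrix $(\partial\mid z)$. The hypothesis gives $IV=JV$ along every arc. Let $p\colon Z\to\operatorname{Spec}R$ be the blow-up of $J$.

By Lemma 2.2, the invertible ideal $J\mathcal O_Z$ is locally generated by a single $r\times r$ minor $\delta$ of $\partial$. Over $\operatorname{Frac}R$, the vector $z$ is a linear combination of the $r$ columns occurring in $\delta$. By Cramer's rule the coefficients have the form $\delta'/\delta$ with $\delta'\in J$, so they are regular where $\delta$ generates. Thus $z$ is locally a boundary on $Z$. By quasi-coherence it is a boundary on every affine open of $Z$.

The scheme $Z$ has dimension at most $d$. It is projective over $R$, so every finite subset lies in an affine open. Choose affine opens successively, each containing the generic points of the complement of the previous ones. The dimension of the complement drops at each step, so $d+1$ affine opens cover $Z$.

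Lemma 2.3 now gives $p^*z^{\otimes(d+1)}=0$. By the projection formula, $z^{\otimes(d+1)}$ maps to zero in
$$
H_0\big(M^{\otimes(d+1)}\otimes\mathbf R\Gamma(Z,\mathcal O_Z)\big).
$$
By (F1), $z^{\otimes(d+1)}=0$.

*Quasi-excellent rings of finite dimension.* Take $S$, $\eta\colon W\to R$ and $m$ as in (F2). The dimension $d'$ of $S$ is finite. Put $w=z^{\otimes(d'+1)}\colon R\to M'$, where $M'=M^{\otimes(d'+1)}$. Every arc of $S$ gives an arc of $R$, so $w\otimes S=0$ by the regular case. Hence $w$ factors through $M'\otimes\eta$, and $w^{\otimes m}=0$. Take $N=m(d'+1)$.

*Semilocal rings.* The product $S$ of the completions at the maximal ideals is excellent, finite-dimensional and faithfully flat over $R$. The map $H_0(M^{\otimes N})\to H_0(M^{\otimes N}\otimes S)$ is injective. Take $N=N(S)$. ∎

By duality, Proposition 3.1 holds with the same $N$ for every morphism in $\mathcal D(R)$ with perfect source.

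*Proof of Theorem D.* By Lemma 2.3 we may work over an admissible ring $R$. Let $N=N(R)$, and let $f\colon E\to F$ vanish along all arcs. Call a morphism *phantom* if its composite with every morphism from a perfect complex is zero.

The restriction of $f$ to $E_{\le n}$ has perfect source, so its $N$th tensor power vanishes. Every morphism from a perfect complex to $E^{\otimes N}$ factors through some $(E_{\le n})^{\otimes N}$. Hence $g=f^{\otimes N}\colon E'\to F'$ is phantom.

For $T\in\mathcal D(R)$, the morphism $g\otimes T$ is also phantom, since a morphism from a perfect complex to $E'\otimes T$ factors through some $E'_{\le n}\otimes T$. So $g\otimes g=(F'\otimes g)(g\otimes E')$ is a composite of two phantoms.

Such a composite $T\xrightarrow{a}T'\xrightarrow{b}T''$ in $\mathcal D(R)$ is zero, by a standard argument (compare [CS]). The telescope triangle
$$
\bigoplus_nT_{\le n}\to\bigoplus_nT_{\le n}\to T\to\bigoplus_nT_{\le n}[1]
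$$
in $\mathbf D(R)$ shows that $a$ factors through a direct sum of perfect complexes, and $b$ kills every morphism from such a sum. Therefore $f^{\otimes2N}=0$. ∎

## 4. The valuative criterion

Lemma 2.1(4) shows that $E\in\sqrt{\langle F\rangle}$ implies $E\preceq F$. For the converse we construct one morphism, from a tensor power of $E$ to an object of $\langle F\rangle$, that splits along every arc.

Let $F\in\mathcal D(R)$ and $m\ge0$, with $F$ represented in degrees $\ge0$. Put $P_m=F_{\le m+1}$. The inclusion $P_m\to F$ is adjoint to a morphism $u_m$, which we complete to a triangle
$$
J_m\xrightarrow{\ \xi_m\ }R\xrightarrow{\ u_m\ }P_m^\vee\otimes F .
$$
Both $J_m$ and $P_m^\vee$ belong to $\mathcal D(R)$ and lie in degrees $\ge-m-2$.

**Lemma 4.1.** *Along any arc $\gamma$, the morphism $(\xi_m)_V$ factors through $t^b\colon V\to V$, where $b=\ell_m(F,\gamma)$.*

*Proof.* We may assume $b>0$. The complex $F_V$ has a summand $L=K(b)[i]$ with $i\le m$. Let $r\colon F_V\to L$ be the projection. Since $L$ is concentrated in degrees $\le m+1$, its inclusion factors through a map $s\colon L\to(P_m)_V$. The composite $(s^\vee\otimes r)\circ(u_m)_V$ is the coevaluation $V\to L^\vee\otimes L$. So the coevaluation kills $(\xi_m)_V$.

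If $b=\infty$, the coevaluation is an isomorphism, and $(\xi_m)_V=0$. If $b<\infty$, then $L^\vee\otimes L\cong V/t^b\oplus V/t^b[-1]$, and the coevaluation generates $H_0=V/t^b$. Hence $(\xi_m)_V$ is killed by $V\to V/t^b$, and so factors through $t^b$. ∎

*Proof of Theorem A for an admissible ring $R$.* Suppose $E\preceq F$. After shifting, both complexes are represented in degrees $\ge0$. Choose $A\ge1$ with $\ell_n(E,\gamma)\le A\,\ell_{An+A}(F,\gamma)$ for all $n\ge0$ and all $\gamma$.

**Step 1: slow down the growth.** We may replace $E$ by its tensor power of order $2A^2$. By Lemma 2.1(2), we then have
$$
\ell_n(E,\gamma)\le A\,\ell_{m(n)}(F,\gamma),\qquad m(n)=A\Big\lfloor\frac n{2A^2}\Big\rfloor+A, \tag{4.1}
$$
for all $n\ge0$ and all $\gamma$. Note that
$$
c_n:=n-A\,(m(n)+2)\ \ge\ \tfrac n2-A^2-2A
$$
tends to infinity.

**Step 2: construct an object of $\langle F\rangle$.** For $0\le j\le A$, put
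$$
Q_n^j=\operatorname{cone}\big(\xi_{m(n)}^{\otimes j}\big),\qquad G^j=\bigoplus_{n\ge0}E_{\ge n}\otimes Q_n^j .
$$
For $0\le j<A$, put
$$
W^j=\bigoplus_{n\ge0}E_{\ge n}\otimes J_{m(n)}^{\otimes j}\otimes P_{m(n)}^\vee .
$$
In each sum the $n$th term lies in degrees $\ge c_n$. So the sums are locally finite and belong to $\mathcal D(R)$.

Apply (2.1) to $\xi_{m(n)}$, tensor with $E_{\ge n}$, and sum over $n$. This gives triangles
$$
W^j\otimes F\to G^{j+1}\to G^j .
$$
Since $G^0=0$, the object $G=G^A$ lies in $\langle F\rangle$. Write $Q_n=Q_n^A$.

As $G$ is also a product, there is a morphism $h\colon E\to G$ whose $n$th component is
$$
E\to E_{\ge n}\to E_{\ge n}\otimes Q_n ,
$$
the second arrow being induced by $R\to Q_n$.

**Step 3: $h$ is a split monomorphism along every arc.** Fix $\gamma$. Decompose the complex $E_V$ as $\bigoplus_{n\ge0}L_n$, where $L_n$ is a finite sum of elementary complexes of degree $n$.

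Put $a=\ell_n(E,\gamma)$. Then $t^a\,\mathrm{id}_{L_n}=0$ in $\mathbf D(V)$. By Lemma 4.1 and (4.1), the morphism $(\xi_{m(n)}^{\otimes A})_V$ factors through $t^a$. So its tensor product with $L_n$ is zero. Therefore $L_n\to L_n\otimes(Q_n)_V$ has a retraction $\rho_n$.

The projection $\pi_n\colon E_V\to L_n$ is a chain map that vanishes in degrees below $n$. It therefore factors through a chain map $\bar\pi_n\colon(E_{\ge n})_V\to L_n$. Define $\rho\colon G_V\to\prod_nL_n=E_V$ by giving its $n$th component:
$$
G_V\longrightarrow(E_{\ge n}\otimes Q_n)_V\xrightarrow{\ \bar\pi_n\otimes1\ }L_n\otimes(Q_n)_V\xrightarrow{\ \rho_n\ }L_n .
$$
The $n$th component of $\rho\, h_V$ is $\pi_n$. Hence $\rho\, h_V$ is the identity.

**Step 4: apply nilpotence.** Complete $h$ to a triangle $W\xrightarrow{f}E\xrightarrow{h}G$. By Step 3, $f$ vanishes along every arc. By Theorem D, $f^{\otimes k}=0$ for some $k$. By (2.1), $E^{\otimes k}\in\langle G\rangle\subseteq\langle F\rangle$. ∎

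*Proof of Theorem A for an admissible scheme.* Let $U_1,\dots,U_r$ be a cover by spectra of admissible rings, and let $\mathcal N_i$ be the kernel of restriction to $U_i$. Suppose $E\preceq F$, and let $\mathcal P$ be a prime containing $F$.

Since $\mathcal N_1\otimes\dots\otimes\mathcal N_r=0$, the prime $\mathcal P$ contains some $\mathcal N_i$. By (F3) and (F4), it is the inverse image of a prime $\mathcal Q$ of $\mathcal D(U_i)$. We have $F|_{U_i}\in\mathcal Q$ and $E|_{U_i}\preceq F|_{U_i}$. The affine case gives $E|_{U_i}\in\mathcal Q$, so $E\in\mathcal P$. By (F4), $E\in\sqrt{\langle F\rangle}$. ∎

## 5. The prime ideals

*Proof of Theorem C.* Limits are taken in $[0,\infty]$. Let $\mathcal Q$ be the class displayed in the theorem. It is closed under finite sums and downward closed for $\preceq$. So it is a thick tensor ideal, by Lemma 2.1(4). It does not contain $\mathcal O_X$.

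If $E,F\notin\mathcal Q$, there is one $A$ for which both limits are positive. By Lemma 2.1(2),
$$
\ell_{2An_i}(E\otimes F,\gamma_i)\ge\min\big(\ell_{An_i}(E,\gamma_i),\,\ell_{An_i}(F,\gamma_i)\big).
$$
Thus $E\otimes F\notin\mathcal Q$, and $\mathcal Q$ is prime.

Conversely, let $\mathcal P$ be a prime. Fix a set of representatives for the objects in degrees $\ge0$. Let $I$ be the set of triples $i=(\Sigma,\Theta,B)$, where $\Sigma$ is a finite set of representatives in $\mathcal P$, $\Theta$ is a finite set of representatives outside $\mathcal P$, and $B\ge1$ is an integer. The set $I$ is directed under the componentwise order. Choose an ultrafilter $\mathcal U$ containing all the sets $\{i:i\ge i_0\}$.

For $i=(\Sigma,\Theta,B)$, put $E_i=\bigotimes_{E\in\Theta}E$ and $F_i=\bigoplus_{F\in\Sigma}F$. Then $E_i\notin\mathcal P$ and $F_i\in\mathcal P$. By Theorem A, $E_i\not\preceq F_i$. So there are $n_i\ge1$ and an arc $\gamma_i$ with
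$$
\ell_{n_i}(E_i,\gamma_i)>B\,\ell_{Bn_i}(F_i,\gamma_i).
$$
The right side is finite. Let $e_i$ be the right side plus one. Lemma 2.1 gives
$$
\frac{\ell_{n_i}(E,\gamma_i)}{e_i}\ge1\quad(E\in\Theta),\qquad
\frac{\ell_{An_i}(F,\gamma_i)}{e_i}<\frac1B\quad(F\in\Sigma,\ A\le B).
$$
Hence the prime defined by these data contains exactly the same representatives as $\mathcal P$. Both are closed under shifts, so they are equal. ∎

If $X$ is the spectrum of a DVR, the relation $\preceq$ can be tested on the identity arc. So every point of the space studied in [SZ] comes from an ultrafilter on the set of pairs $(n,e)$.

## 6. Virtual subschemes and the classification

Let $\Delta\subseteq Z$ be a virtual subscheme of a noetherian scheme $X$, and let $\gamma\colon\operatorname{Spec}V\to X$ be an arc. There is an extension of DVRs $V\subseteq V'$ over which $\gamma$ lifts to $Z$. To find one, choose a closed point in the generic fibre of $Z\times_X\operatorname{Spec}V$, and apply the Krull–Akizuki theorem and the valuative criterion of properness.

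The ideal of $\Delta$ pulls back to an ideal of $V'$ whose two extensions to $V'\otimes_VV'$ agree. By faithfully flat descent, this ideal is $t^aV'$ for a unique $a\in\mathbb N\cup\{\infty\}$. Put $\operatorname{ord}_\gamma\Delta=a$. A second lift, over $V''$, gives the same value, as one sees in the faithfully flat $V$-algebra $V'\otimes_VV''$.

The order is multiplied by the ramification index under extension of $V$, and $\operatorname{ord}_\gamma(A\Delta)=A\operatorname{ord}_\gamma\Delta$.

**Lemma 6.1.** *We have $\Delta\le\Delta'$ if and only if $\operatorname{ord}_\gamma\Delta\le\operatorname{ord}_\gamma\Delta'$ for all arcs $\gamma$.*

*Proof.* For the forward implication, lift arcs to a cover on which the containment holds. For the converse, let $I,I'$ be the ideals of $\Delta,\Delta'$ pulled back to a reduced irreducible component of $Z\times_XZ'$. The ideals $I\subseteq I+I'$ agree along all arcs. If $I+I'\ne0$, blow it up. Lemma 2.2 then gives $I'\subseteq I$. The disjoint union over all components is the required cover. ∎

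The next two propositions show that the functions $\ell_n(E,-)$ and the order functions of virtual subschemes are the same, up to a uniform factor.

**Proposition 6.2.** *For $E\in\mathcal D(X)$ and $n\in\mathbb Z$, there is a virtual subscheme $\Delta_n(E)$ with $\operatorname{ord}_\gamma\Delta_n(E)=\ell_n(E,\gamma)$ for every arc.*

*Proof.* For a noetherian $X$-scheme $Y$, let $\mathfrak a_Y\subseteq\mathcal O_Y$ be the annihilator of $\bigoplus_{i\le n}H_i(E_Y)$.

Say that $E$ is *diagonal* over a local ring $B$ if $E_B$ is the direct sum of a complex in degrees $>n$ and finitely many complexes $L_k[i_k]$ with $i_k\le n$, subject to two conditions:

- each $L_k$ is either $\operatorname{cone}(b_k\colon B\to B)$, or $B$, in which case we put $b_k=0$;
- the ideals $(b_k)$ are totally ordered by inclusion.

In this situation the annihilator of $\bigoplus_{i\le n}H_i(E_B)$ is the smallest of the $(b_k)$, or $B$ if there are none. This description persists under any base change.

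Suppose $Z\to X$ is a proper surjection such that $E$ is diagonal over every local ring of $Z$. Then $\mathfrak a_Y=\mathfrak a_Z\mathcal O_Y$ for every noetherian $Z$-scheme $Y$. Applied to the two projections from $Z\times_XZ$, this shows that $\mathfrak a_Z$ defines a virtual subscheme. Applied to lifted arcs, it shows that the order of this virtual subscheme is $\ell_n(E,-)$.

It remains to construct $Z$. By passing to the reduced irreducible components, we may assume that $X$ is integral. On each member of a finite affine cover, represent $E$ by a bounded-below complex of finite free modules. Consider the differentials $\partial_i\colon E_i\to E_{i-1}$ for $i\le n+1$, together with their block sum. Extend each nonzero ideal of minors of these finitely many matrices to a coherent ideal on $X$. Let $Z$ be the blow-up of the product of these ideals. Over a local ring $B$ of $Z$, all the ideals of minors are principal.

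A matrix over a local domain whose ideals of minors $I_j$ are all principal can be diagonalized. Indeed, if the matrix is nonzero, some entry $b$ divides all the others. Clearing its row and column gives $\operatorname{diag}(b,\Phi)$, with $I_{j+1}=b\,I_j(\Phi)$, and we continue by induction. For a matrix that is already diagonal, the same induction shows that its entries are totally ordered by divisibility.

So for $i\le n+1$ the image of $\partial_i$ over $B$ is free, and we can write $E_i\otimes B=\ker\partial_i\oplus E_i'$. The complex $E_B$ is then the sum of a complex in degrees $>n$ and the two-term complexes $E_i'\to\ker\partial_{i-1}$ for $i\le n+1$. These have the same ideals of minors as the $\partial_i$, so they can be diagonalized. The condition on the block sum shows that all their entries are totally ordered. Thus $E$ is diagonal over $B$. ∎

**Proposition 6.3.** *Let $X$ be noetherian of finite dimension $d$, and let $\Delta\subseteq Z$ be a virtual subscheme. There is $C\in\mathcal D(X)$, in degrees $\ge-d$, such that*
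$$
\operatorname{ord}_\gamma\Delta\le\ell_0(C,\gamma),\qquad\ell_n(C,\gamma)\le(d+1)\operatorname{ord}_\gamma\Delta
$$
*for every arc $\gamma$ and every $n$.*

*Proof.* Choose a closed point in the fibre of $Z$ over each generic point of $X$. Replace $Z$ by the union of the closures of these points, and $\Delta$ by its inverse image. The order function is unchanged, and now $\dim Z\le d$ by the dimension inequality. Let $q\colon\Delta\to X$ be the structure map, and put $C=\mathbf Rq_*\mathcal O_\Delta$. It has coherent homology in degrees $-d,\dots,0$.

Fix an arc. It factors through an affine open, so we may assume $X=\operatorname{Spec}R$. After extending $V$, we may also assume that it lifts to $Z$. Put $a=\operatorname{ord}_\gamma\Delta$.

The lift restricts to a morphism $\operatorname{Spec}V/t^a\to\Delta$. So the map $R\to V/t^a$ factors through $C$ in $\mathbf D(R)$. The induced $V$-linear map $H_0(C_V)\to V/t^a$ is therefore surjective. This proves the first inequality.

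For the second, pull back the equality of subschemes of $Z\times_XZ$ along $Z\times_X\operatorname{Spec}V\to Z\times_XZ$. We obtain
$$
\Delta\times_X\operatorname{Spec}V=Z\times_X\operatorname{Spec}V/t^a .
$$
Thus $t^a=0$ in the sheaf of rings $\mathcal Tor_0^R(\mathcal O_\Delta,V)$. All the sheaves $\mathcal Tor_j^R(\mathcal O_\Delta,V)$ are modules over it, so $t^a$ kills them. The projection formula gives a spectral sequence of $V$-modules
$$
H^s\big(\Delta,\mathcal Tor^R_j(\mathcal O_\Delta,V)\big)\Longrightarrow H_{j-s}(C_V).
$$
Its terms vanish unless $0\le s\le d$. Hence $t^{(d+1)a}$ kills all the homology of $C_V$. ∎

*Proof of Theorem B.* By Proposition 6.2, Lemma 6.1 and Theorem A, the assignment
$$
\sqrt{\langle E\rangle}\longmapsto(\Delta_n(E))_{n\ge1}\in\mathcal L(X)
$$
is well defined, and it preserves and reflects the order.

To prove surjectivity, take $\Delta_1\le\Delta_2\le\cdots$. The dimension $d$ of $X$ is finite. Choose $C_n$ for $\Delta_n$ by Proposition 6.3, and put
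$$
E=\bigoplus_{n\ge1}C_n[n+d].
$$
The $n$th term lies in degrees $\ge n$, so $E\in\mathcal D(X)$. For all $n\ge1$ and all $\gamma$,
$$
\ell_n(E,\gamma)\le(d+1)\operatorname{ord}_\gamma\Delta_n,\qquad
\operatorname{ord}_\gamma\Delta_n\le\ell_{n+d}(E,\gamma)\le\ell_{(d+1)n}(E,\gamma).
$$
So $\Delta_\bullet(E)$ and $\Delta_\bullet$ have the same class. The remaining assertions follow from (F4). ∎

**Example 6.4 (Dedekind domains).** Over a Dedekind domain $R$, one can take $Z=\operatorname{Spec}R$ in Proposition 6.2. So $\mathcal L(\operatorname{Spec}R)$ consists of the classes of decreasing sequences of ideals, where $I_\bullet\preceq J_\bullet$ means that $J_{An}^A\subseteq I_n$ for some $A$ and all $n$. A complex $E$ corresponds to $I_n=\operatorname{Ann}\bigoplus_{i\le n}H_i(E)$.

**Example 6.5 (virtual subschemes are needed).** Let $R=k[x,y]$ act on $M_n=k[s,y]/(s^n,y^n)$ through $x\mapsto sy$, and put $E=\bigoplus_{n\ge1}M_n[n]$. Take $V=k(u)[[t]]$ and the arcs
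$$
\gamma_1\colon(x,y)\mapsto(ut,t),\qquad\gamma_2\colon(x,y)\mapsto(ut^2,t).
$$
Along $\gamma_1$, the ring $\operatorname{Tor}_0^R(M_n,V)$ satisfies $t(s-u)=0$, and $s-u$ is a unit. So $t$ kills all the Tor modules, and $\ell_n(E,\gamma_1)\le1$. Along $\gamma_2$, this ring surjects onto $V/t^n$ by $s\mapsto ut$, so $\ell_n(E,\gamma_2)\ge n$.

Both arcs induce monomial valuations, and every ideal of $R$ satisfies $\operatorname{ord}_{\gamma_2}\le2\operatorname{ord}_{\gamma_1}$. Hence no sequence of closed subschemes of the plane represents $\sqrt{\langle E\rangle}$.

## 7. Consequences and sharpness

### An effective thick subcategory theorem

For a perfect complex $P$, put $\ell(P,\gamma)=\sup_n\ell_n(P,\gamma)$. For perfect $P$ and $Q$, define two numbers, each possibly infinite.

- $\lambda(P,Q)$ is the least integer $A\ge1$ with $\ell(P,\gamma)\le A\,\ell(Q,\gamma)$ along all arcs.
- $\operatorname{lev}(P,Q)$ is the least $s\ge1$ such that $P$ is a summand of an iterated extension of $s$ objects of the form $Q\otimes W$, with $W$ perfect.

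The Hopkins–Neeman theorem says that $\operatorname{lev}(P,Q)$ is finite exactly when $\operatorname{Supp}P\subseteq\operatorname{Supp}Q$.

**Theorem 7.1.** *Over an admissible ring $R$,*
$$
\lambda(P,Q)\le\operatorname{lev}(P,Q)\le N(R)\,\lambda(P,Q).
$$
*If $R$ is regular, one may take $N(R)=\dim R+1$.*

*Proof.* The first inequality follows from Lemma 2.1. For the second, suppose $A=\lambda(P,Q)$ is finite, and put $N=N(R)$. Let $\xi$ be the fibre of $R\to Q^\vee\otimes Q$. Apply Lemma 4.1 to a shift of $Q$, with $m$ large. It shows that $\xi^{\otimes A}\otimes P$ vanishes along all arcs.

Proposition 3.1 gives $\xi^{\otimes AN}\otimes P^{\otimes N}=0$. Since $P$ is a retract of $P^{\otimes N}\otimes(P^\vee)^{\otimes(N-1)}$, we get $\xi^{\otimes AN}\otimes P=0$. So $P$ is a summand of $\operatorname{cone}(\xi^{\otimes AN})\otimes P$. Now apply (2.1). ∎

### What homology determines

Write $H(E)=\bigoplus_nH_n(E)[n]$. The next theorem addresses Zhu's question on cohomology.

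**Theorem 7.2.** *Let $R$ be regular. Then $\sqrt{\langle E\rangle}=\sqrt{\langle H(E)\rangle}$ for every $E\in\mathcal D(R)$ if and only if $\dim R\le2$.*

*Proof.* Suppose $\dim R\le2$. Fix an arc, and localize at the image $\mathfrak p$ of its closed point.

If $\mathfrak pV=0$, Nakayama's lemma shows that $\ell_n(E,\gamma)$ is $0$ when $H_i(E)_{\mathfrak p}=0$ for all $i\le n$, and is $\infty$ otherwise. So it equals $\ell_n(H(E),\gamma)$.

If $\mathfrak pV\ne0$, we claim that $V$ has flat dimension at most one. Only $\operatorname{Tor}_2$ in height two needs checking. There $\operatorname{Tor}_2(k(\mathfrak p),V)=(0:_V\mathfrak p)=0$. Every finite $R_{\mathfrak p}$-module is an extension of a module of projective dimension at most one by a module of finite length. This proves the claim. We therefore have exact sequences
$$
0\to\operatorname{Tor}_0(H_i(E),V)\to H_i(E_V)\to\operatorname{Tor}_1(H_{i-1}(E),V)\to0 .
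$$
They give $\ell_n(H(E),\gamma)\le\ell_n(E,\gamma)\le2\,\ell_n(H(E),\gamma)$. Theorem A now shows that the two radical ideals agree.

Suppose $\dim R\ge3$. Choose a prime $\mathfrak p$ of height three and $x,y,z\in R$ generating $\mathfrak pR_{\mathfrak p}$. Let $\gamma$ be the arc given by $V=R_{\mathfrak p}/(y,z)$, with uniformizer $x$.

We first work over the polynomial ring $S=\mathbb Z[x,y,z]$. For $n\ge1$, put
$$
B_n=S/(x^iy^{n-i},\,x^iz^{n-i}:0\le i\le n)=\bigoplus_{i=0}^{n-1}x^i\,\mathbb Z[y,z]/(y^{n-i},z^{n-i}).
$$
Multiplication by $x$ acts through the surjections $\mathbb Z[y,z]/(y^j,z^j)\to\mathbb Z[y,z]/(y^{j-1},z^{j-1})$. The higher Koszul homology of the source with respect to $y,z$ is generated by the cycles
$$
y^{j-1}e_y,\qquad z^{j-1}e_z,\qquad(yz)^{j-1}e_y\wedge e_z .
$$
These map to zero. So $x$ kills $\operatorname{Tor}_i^S(B_n,S/(y,z))$ for $i=1,2$.

Let $u\colon S/x^n\to B_n$ be the quotient map, and let $T$ be its cone. The homology of $T\otimes S/(y,z)$ consists of these two Tor modules. Hence $x^2$ kills the perfect complex $T\otimes S/(y,z)$, and also its dual. Define
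$$
C_n=\operatorname{cone}\Big(B_n^\vee[1]\xrightarrow{u^\vee[1]}(S/x^n)^\vee[1]\cong S/x^n\xrightarrow{\,u\,}B_n\Big)\otimes_SR .
$$
It is an extension of the base changes of $T$ and $T^\vee[2]$. So $\ell_j(C_n,\gamma)\le4$ for all $j$.

The module $B_n$ is a finite iterated extension of copies of $S/(x,y,z)$. This has two consequences. First, $C_n$ lies in degrees $\ge-1$. Second, over $R_{\mathfrak p}$ the complexes $B_n$ and $B_n^\vee$ are concentrated in degrees $0$ and $-3$ respectively. Thus $H_0(C_n)_{\mathfrak p}=B_n\otimes_SR_{\mathfrak p}$, whose quotient by $(y,z)$ is $V/x^n$.

Put $E=\bigoplus_{n\ge1}C_n[n]$. Then $\ell_n(E,\gamma)\le4$, while $\ell_n(H(E),\gamma)\ge n$. By Lemma 2.1(4), $H(E)\notin\sqrt{\langle E\rangle}$. ∎

### Finite dimension is necessary

**Theorem 7.3.** *If $R$ is noetherian of infinite dimension, there are $E,F\in\mathcal D(R)$ with $\ell_n(E,\gamma)=\ell_n(F,\gamma)$ for all $n$ and $\gamma$, but $E\notin\sqrt{\langle F\rangle}$.*

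*Proof.* Choose maximal ideals $\mathfrak m_n$ of strictly increasing positive heights $h_n$. For each $n$, write $h=h_n$ and choose a system of parameters $x_1,\dots,x_h$ of $R_{\mathfrak m_n}$. Put $u_n=x_1\cdots x_h$. Let $I_n\subseteq J_n$ be the contractions to $R$ of $(x_1^h,\dots,x_h^h)$ and $(x_1^h,\dots,x_h^h,u_n)$.

These two ideals have the same order along every arc. Moreover $\ell_j(R/I,\gamma)=\operatorname{ord}_\gamma I$ for every ideal $I$ and every $j\ge0$. So
$$
E=\bigoplus_{n\ge1}R/I_n[n],\qquad F=\bigoplus_{n\ge1}R/J_n[n]
$$
have the same functions $\ell_j$.

Consider the objects $T$ for which there is a single $s$ with $u_n^sH_*(T)_{\mathfrak m_n}=0$ for all $n$. They form a thick subcategory. It contains every $F\otimes W$, and hence contains $\langle F\rangle$.

On the other hand, $H_{qn}(E^{\otimes q})_{\mathfrak m_n}=R/I_n$ for every $q\ge1$. The monomial theorem [Hoc, An] says that $(x_1\cdots x_h)^{j}\notin(x_1^{j+1},\dots,x_h^{j+1})$ for every system of parameters and every $j\ge0$. So $u_n^{h_n-1}$ does not kill $R/I_n$. Since $h_n\to\infty$, no tensor power of $E$ lies in $\langle F\rangle$. ∎
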